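\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bu}{\mathbf u}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cX}{\mathcal X}
\newcommand{\fast}{\mathbf 1_{\rm fast}}\newcommand{\slow}{\mathbf 1_{\rm slow}}
\allowdisplaybreaks

\begin{document}
\title{Global strong solutions to energy-supercritical compressible Navier--Stokes equations with arbitrary radial data in $\R^2$}
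\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Cauchy problem for the isentropic compressible Navier--Stokes equations in the plane, with constant viscosities, pressure $\rho^\gamma$ and vacuum at far field. We show that there is an absolute constant $\gamma_0$, independent of the data and of the viscosities, such that for each $\gamma\ge\gamma_0$ every radially symmetric strong solution is global. No smallness is assumed and the center of symmetry is included. For any fixed $\gamma$ the energy is supercritical for the scaling of the system. We replace it by a new monotone quantity, a higher-order entropy which depends on the amount of the same entropy enclosed by each circle. It controls a subcritical norm and yields an upper bound for the density.
\end{abstract}

\noindent\textbf{AMS Subject Classification 2020:} 35Q30, 76N10, 35B44.

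\section{Introduction}

A viscous isentropic gas in the plane, with density $\rho\ge0$ and velocity $\bu$, is governed by
\begin{equation}\label{cns}
\begin{cases}
\rho_t+\Div(\rho\bu)=0,\\
\rho\bu_t+\rho\bu\cdot\nabla\bu+\nabla P=\mu\Delta\bu+(\mu+\lambda)\nabla\Div\bu .
\end{cases}
\end{equation}
Here $P=\rho^\gamma$ with $\gamma>1$, and the viscosities are constants with
\begin{equation}\label{visc}
\mu>0,\qquad \mu+\lambda\ge0 .
\end{equation}
We prescribe
\begin{equation}\label{data}
(\rho,\rho\bu)|_{t=0}=(\rho_0,\rho_0\bu_0),
\end{equation}
with vacuum at far field. Whether large solutions stay regular is a basic question about this system. It is already difficult for radial flows, since the gas may focus at the center.

Lions \cite{Lions} and Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP} constructed large weak solutions. Radial weak solutions are due to Hoff \cite{Hoff92} and Jiang and Zhang \cite{JZ}; these works leave open whether the density is bounded at the origin. Large strong solutions are global in one dimension \cite{KS}, and for radial flows in an annulus \cite{CK}. With the origin included, the known results for arbitrary data use density-dependent viscosities: see Vaigant and Kazhikhov \cite{VK}, Li, Liang and Ye \cite{LLY} and, for radial flows, Huang and Meng \cite{HM} and Li \cite{KL}. In three dimensions radial solutions with constant viscosities can implode, as Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} proved.

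For \eqref{cns}--\eqref{data}, local strong solutions were obtained by Li and Liang \cite{LL}, and global ones of small energy by Li and Xin \cite{LX}. Lei and Xin \cite{LeiXin} observed that the system is invariant under
\begin{equation}\label{scal}
(\rho,\bu)\mapsto\big(k^{\frac1\gamma}\rho,\ k^{\frac{\gamma-1}{2\gamma}}\bu\big)\big(k^{\frac{\gamma+1}{2\gamma}}x,\,kt\big).
\end{equation}
Wen and Wu \cite{WW} recently proved global existence when a quantity invariant under \eqref{scal} is small; see also L\"u and Song \cite{LS} and Xu and Zhong \cite{XZ}. The obstacle to removing smallness is that \eqref{scal} multiplies the energy by $k^{-1/\gamma}$. Thus, whatever the value of $\gamma$, a bound on the energy allows arbitrarily large Reynolds numbers at small scales. We overcome this obstacle for radial flows and all $\gamma$ above a fixed number.

\subsection*{Notation}
\begin{itemize}
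\item $r=|x|$, \ $\dot f=f_t+\bu\cdot\nabla f$, \ $\|f\|_s=\|f\|_{L^s(\R^2)}$.
\item $\bar x=(\mathrm e+|x|^2)^{1/2}\log^{1+\eta_0}(\mathrm e+|x|^2)$, with $\eta_0>0$ fixed.
\item $\ell=\frac2{\gamma-1}$, \ $\eps=2\ell$, \ $p=2+\eps$.
\item Until Section \ref{sec:dens}, $c$, $C$ and the constants in $\asymp$ and $O(\cdot)$ are absolute. In particular they do not depend on $\gamma$. By $o(1)$ we denote a number that depends only on $\gamma$ and tends to $0$ as $\gamma\to\infty$.
\end{itemize}

Our main result is the following.

\begin{theorem}\label{main}
There is an absolute constant $\gamma_0$ with the following property. Let $\gamma\ge\gamma_0$ and let \eqref{visc} hold. Let $\rho_0=\rho_0(r)\ge0$, $\rho_0\not\equiv0$, and $\bu_0=u_0(r)x/r$ satisfy
\[
\bar x^{a_0}\rho_0\in L^1\cap H^1\cap W^{1,q_0},\qquad \sqrt{\rho_0}\,\bu_0\in L^2,\qquad\nabla\bu_0\in L^2
\]
for some $a_0>1$, $q_0>2$. Then \eqref{cns}--\eqref{data} has a unique global strong solution. It is radial, and for every $T<\infty$
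\begin{equation}\label{reg}
\left\{\begin{aligned}
&\rho\in C([0,T];L^1\cap H^1\cap W^{1,q_0}),\qquad \bar x^{a_0}\rho\in L^\infty(0,T;L^1\cap H^1\cap W^{1,q_0}),\\
&\nabla\bu,\ \sqrt\rho\,\bu,\ \bar x^{-1}\bu,\ \sqrt{t\rho}\,\dot\bu\in L^\infty(0,T;L^2),\qquad \sqrt\rho\,\dot\bu,\ \sqrt t\,\nabla\dot\bu\in L^2(0,T;L^2),\\
&\nabla\bu\in L^2(0,T;H^1)\cap L^{\frac{q_0+1}{q_0}}(0,T;W^{1,q_0}),\qquad \sqrt t\,\nabla\bu\in L^2(0,T;W^{1,q_0}).
\end{aligned}\right.
\end{equation}
\end{theorem}

\begin{remark}
The order of the quantifiers matters. We do not choose $\gamma$ large in terms of the data. The equation is fixed first, and then all radial data are covered, however small the viscosities are. The data are those of \cite{WW}, with symmetry in place of smallness. They may vanish on any set, including a neighborhood of the origin.
\end{remark}

\begin{remark}
The number $\gamma_0$ given by the proof is very large and we do not compute it. We do not treat the physical exponents $\gamma\le2$, flows with swirl, or flows without symmetry.
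\end{remark}

We outline the proof. The integral $\int\rho(|\bu|+\rho^{1/\ell})^p\,dx$ is subcritical for \eqref{scal}. It is comparable to one of the weak entropies of Lions, Perthame and Tadmor \cite{LPT}. Two things prevent this entropy from decreasing.

The first is viscosity, which produces a term with the gradient of the density. In one dimension Chen and Perepelitsa \cite{CP} estimate that gradient directly, which is not possible here. We instead evaluate the entropy flux at the total stress $\Pi=P-(2\mu+\lambda)\Div\bu$. The error then involves the acceleration. It is controlled by the parabolic equation for $\Pi$, that is, for the effective viscous flux (compare \cite{Hoff95,CDNP}).

The second is geometric focusing, which produces a source of relative size $\eps$ at every scale. We absorb it by three odd corrections of Morawetz type. One is the odd entropy of \cite{LPT}, which acts on subsonic states. The other two act on supersonic states. Their weights depend on how much entropy lies inside the given circle, in the spirit of the interaction functionals of Bony \cite{Bony} and of Golse and Perthame \cite{GP}. Dissipation changes such weights, and the resulting errors cannot be summed over all scales. The main new idea is to let the weight depend on the enclosed \emph{corrected} entropy $W$. Then $W$ solves an ordinary differential equation in $r$, and these errors turn into an integrating factor; see Proposition \ref{mono}.

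Section \ref{sec:pre} contains the local entropy inequalities. Section \ref{sec:proof} contains the monotonicity formula, the upper bound of the density and the proof of Theorem \ref{main}.

\section{Preliminaries}\label{sec:pre}

Throughout, $\gamma$ is large and $(\rho,\bu)$ is a radial solution in the class \eqref{reg}, considered at positive times. After dilating $x$ and $t$ by the same factor we may assume $2\mu+\lambda=1$. Write $\bu=ux/r$ and
\[
a=u/r,\qquad D=\Div\bu=u_r+a,\qquad \Pi=P-D .
\]
Then
\begin{equation}\label{rad}
\dot\rho=-\rho D,\qquad \rho\dot u=-\Pi_r,\qquad \dot\Pi=-\gamma PD-\tfrac1r(r\dot u)_r+u_r^2+a^2 .
\end{equation}
We fix the parameters
\begin{equation}\label{par}
K=\log\gamma,\quad \kappa=\gamma^{-3/4},\quad \delta=\frac1{K\sqrt\gamma},\quad \theta=\frac1{K\gamma},\quad \Lambda=K^{12}\gamma,\quad X=K^{10}\sqrt\gamma .
\end{equation}
Note that $\eps\asymp1/\gamma$ and $\gamma^\ell\asymp1$.

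For $\tau\in\R$ let $h(\tau)=\ell\sqrt\gamma\,|\tau|^{1/(2+\ell)}$. Without an argument, $h$ means $h(P)$, so that $u\pm h$ are the Riemann invariants. We have
\[
\rho\asymp h^\ell,\qquad |\tau|\asymp\gamma h(\tau)^{2+\ell},\qquad P\asymp\gamma\rho h^2 .
\]
Put $\hat P=\max(P,|\Pi|)$, $\hat h=h(\hat P)$, $Y=|u|+h$ and $Z=|u|+\hat h$. We often use the alternative
\begin{equation}\label{alt}
\hat P\le2|D|,\qquad\text{or else}\qquad \hat P\le2P\ \text{ and }\ Z\le2Y .
\end{equation}
The quantity $Q(\xi)=r|\xi|^{1+\ell}/\kappa$ is a local Reynolds number. Let $\zeta(\xi)=\min(1,Q(\xi))$. Define the even convex function $g$ by
\[
g(0)=0,\qquad g'(\tau)=\sgn(\tau)h(\tau)^\eps,\qquad\text{so that}\quad g''(\tau)=\frac{2h(\tau)^\eps}{\gamma|\tau|}.
\]
Our estimates are expressed through the nonnegative quantities
\begin{gather*}
\cD=Z^\eps D^2,\qquad \cA=g''(\Pi)\rho\dot u^2,\qquad \cB=\big(|u|^\eps+h(a)^\eps\big)a^2,\\
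\cS=\zeta(Y)\frac{PY^{p-1}}r,\qquad \cM=\zeta(Z)\frac{|D|Z^{p-1}}r,\qquad \cT=\frac{\rho Y^{p+1}}r .
\end{gather*}
On $\{\Pi=0\}$ we have $\rho\dot u=0$ a.e., and we set $\cA=0$ there. From the definitions,
\begin{equation}\label{ST}
\eps\cS\asymp\zeta(Y)(h/Y)^2\,\cT,\qquad\qquad \cT\le C\kappa Q(Y)\,\cB\quad\text{if }|u|\ge Y/3 .
\end{equation}

\begin{lemma}\label{elem}
We have
\begin{gather}
P|a|Y^\eps+Z^\eps a^2\le C(\cD+\cS+\gamma\kappa\cB),\label{e1}\\
\delta\cM\le o(1)(\cD+\cB+\eps\cS).\label{e2}
\end{gather}
\end{lemma}
\begin{proof}
If $Q(Y)\ge1$ or $|a|\le Y^{2+\ell}/\kappa$, then $P|a|Y^\eps\le\cS$. Otherwise $P\le C\gamma\kappa|a|$ and $Y^\eps\le Ch(a)^\eps$, so $P|a|Y^\eps\le C\gamma\kappa\cB$. Next, $\hat h^\eps a^2\le\cB$ if $|a|\ge\hat P$. If $|a|\le\hat P$, then $\hat h^\eps a^2\le C(\cD+P|a|Y^\eps)$ by \eqref{alt}. This proves \eqref{e1}.

If $\hat h\ge2Y$, then $|D|\ge c\gamma Z^{2+\ell}$ and $\cM\le C\cD/(\gamma\kappa)$. Otherwise $Z\le3Y$ and
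\[
\delta\cM\le K^{-1}\cD+CK\delta^2\zeta(Y)^2Y^p/r^2 .
\]
Here $\zeta(Y)^2Y^p/r^2$ is at most $C\cB$ if $|u|\ge h$, and at most $C\eps\cS/\kappa$ if $|u|\le h$. Since $K\delta^2/\kappa=o(1)$, \eqref{e2} follows.
\end{proof}

Let $\sigma$ be the probability measure on $[-1,1]$ with density proportional to $(1-s^2)^{(\ell-1)/2}$. It satisfies $\sigma(I)\le C|I|^{1/2}$ for intervals $I$. For a function of $s$ and $\xi$ we write $\av{\cdot}_\tau$ for its $\sigma$-average with $\xi=u+h(\tau)s$, and $\av\cdot=\av\cdot_P$. For $\psi=\psi(\xi)$ set
\[
\eta[\psi]=\av\psi,\qquad q^\tau[\psi]=\int_0^\tau\av{\psi'}_{\tau'}\,d\tau',\qquad q[\psi]=q^\Pi[\psi].
\]
Thus $\eta$ and $q^P$ form the entropy pair of \cite{LPT} in Lagrangian form. Integration by parts in $s$ gives the first identity below, and the second follows from it by differentiating in $\tau$:
\begin{equation}\label{ibp}
\av{s\psi}_\tau=\frac{h(\tau)}{1+\ell}\av{(1-s^2)\psi'}_\tau,\qquad q^\tau[\psi]=\frac{\gamma\ell\,\tau}{h(\tau)}\av{s\psi}_\tau .
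\end{equation}
In particular $\partial_uq^P=\rho^2\partial_\rho\eta$. Considering $h(\tau)\le|u|/2$ and $h(\tau)\ge|u|/2$ separately, we also get
\begin{equation}\label{odd}
|\av{s\psi''}_\tau|\le\frac{C\,h(\tau)}{|u|+h(\tau)}\ \sup_{|\xi|\le|u|+h(\tau)}\big(|\psi''|+|\xi\psi'''|\big).
\end{equation}

For $\psi=\psi(\xi,r,t)$ define the entropy production
\[
\cP[\psi]=\rho\,(\eta[\psi])^{\textstyle\cdot}+\tfrac1r\big(rq[\psi]\big)_r .
\]
Primes denote $\xi$-derivatives. By \eqref{rad} and the chain rule,
\begin{equation}\label{prod}
\cP[\psi]=\cP_0[\psi]+\rho\,\eta[\psi_t]+\rho u\,\eta[\psi_r]+q[\psi_r],
\end{equation}
where
\begin{equation}\label{P0}
\cP_0[\psi]=-D\int_\Pi^P\av{\psi''}_\tau\,d\tau+\rho\dot u\big(\av{\psi'}_P-\av{\psi'}_\Pi\big)+\frac1r\int_0^\Pi\av{\psi'-u\psi''}_\tau\,d\tau .
\end{equation}
We call $\psi$ a \emph{symbol of size $A$} if $|\partial_\xi^j\psi|\le A\zeta(\xi)|\xi|^{p-j}$ for $0\le j\le3$.

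\begin{lemma}\label{sym}
If $\psi$ is a symbol of size $A$, then
\begin{equation}\label{s1}
|\cP_0[\psi]|+|q[\psi]|/r\le CA\big(\cD+\sqrt{\cD\cA}+\cM+\cS\big).
\end{equation}
If $\psi(\xi,r)$ is the sum of such a symbol and a function linear in $\xi$, then
\begin{equation}\label{s2}
\cP[\psi]=\rho u\,\eta[\psi_r]+\frac1r\int_0^\Pi\av{\psi'-\xi\psi''+r\psi_r'}_\tau\,d\tau+\cC[\psi]+O\big(A(\cD+\sqrt{\cD\cA}+\cM)\big),
\end{equation}
where $\cC[\psi]=\frac1r\int_0^Ph(\tau)\av{s\psi''}_\tau\,d\tau$.
\end{lemma}
\begin{proof}
The first term of \eqref{P0} is $O(A\cD)$. The derivative of $\av{\psi'}_\tau$ with respect to $h(\tau)$ is $\av{s\psi''}_\tau$, and $|h-h(\Pi)|\le\hat h|D|/\hat P$. By \eqref{odd}, the second term is therefore at most
\[
CA\rho|\dot u|\,Z^{\eps-1}\hat h^2\frac{|D|}{\hat P}\le CA\,\cD^{1/2}\Big(\rho\dot u^2\,\frac{\rho\hat h^{2+\eps}}{\hat P^2}\Big)^{1/2}\le CA\sqrt{\cD\cA}.
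\]
In the last step we used $\rho\hat h^2\le C\hat P/\gamma$ and $g''(\hat P)\le g''(\Pi)$. The third term and $q[\psi]/r$ are bounded by $CA\zeta(Z)Z^{p-1}\hat P/r$, so \eqref{alt} gives \eqref{s1}. For \eqref{s2}, write $u=\xi-h(\tau)s$ in the third term. In the part containing $h(\tau)s\psi''$, changing the upper limit from $\Pi$ to $P$ costs $O(A\cM)$.
\end{proof}

\begin{lemma}\label{visclem}
Let $\mathfrak g=g(\Pi)-g(P)$. Then $|\mathfrak g|\le Z^\eps|D|$ and
\begin{gather}
\cP[|\xi|^p]\le-c\cD+C\eps\big(\sqrt{\cD\cA}+P|a|Y^\eps+Z^\eps a^2\big),\label{v1}\\
\dot{\mathfrak g}+D\mathfrak g+\tfrac1r\big(rg'(\Pi)\dot u\big)_r\le-\cA+C\gamma\cD+CZ^\eps a^2,\label{v2}\\
\tfrac1r(r^2\cB)_r\le-\cB+C\cD .\label{v3}
\end{gather}
\end{lemma}
\begin{proof}
Let $\psi=|\xi|^p$. Then $\av{\psi''}_\tau\ge c(|u|+h(\tau))^\eps$, and $|\tau|\ge\hat P/2$ on at least a quarter of the interval between $\Pi$ and $P$. So the first term of \eqref{P0} is at most $-c\cD$. Next,
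\[
\Big|\int s\big(|v+s|^\eps-1\big)d\sigma\Big|\le C\eps|v|(1+|v|)^{\eps-2}.
\]
For $|v|\ge2$ this follows from the mean value theorem. For $\frac12\le|v|\le2$ it follows from $\big||t|^\eps-1\big|\le C\eps\big|\log|t|\big|$ on $|t|\le3$. For $|v|\le\frac12$ use also that the integral is odd in $v$, and put the $v$-derivative on the density of $\sigma$ near $s=-v$. Hence
\[
|\av{s\psi''}_\tau|\le C\eps|u|h(\tau)(|u|+h(\tau))^{\eps-2}.
\]
As in Lemma \ref{sym}, the second term of \eqref{P0} is now $O(\eps\sqrt{\cD\cA})$. Since $\psi'-\xi\psi''=-\eps\psi'$ and $|\av{\psi'}_\tau|\le C|u|Z^\eps$, the third is $O(\eps|\Pi||a|Z^\eps)$. With \eqref{alt} we get \eqref{v1}.

By \eqref{rad}, the left side of \eqref{v2} equals
\[
-\cA+g'(\Pi)(u_r^2+a^2)+D\mathfrak g-\gamma PD\big(g'(\Pi)-g'(P)\big).
\]
To justify this, replace $g''$ by $\min(g'',n)$ and let $n\to\infty$; monotone convergence shows that $\cA$ is locally integrable. Considering $|D|\le P/2$ and $|D|\ge P/2$ gives $P|g'(\Pi)-g'(P)|\le C\hat h^\eps|D|$, and \eqref{v2} follows.

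Finally $\frac1r(|u|^p)_r=p|u|^\eps a(D-a)$. Also $h(a)^\eps a^2$ is a multiple of $|a|^n$ with $n=2+2/\gamma$, and $\frac1r(r^2|a|^n)_r=(2-2n)|a|^n+n|a|^{n-2}aD$. Young's inequality and $h(D)\le2Z$ give \eqref{v3}.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

We start from the known local theory.

\begin{proposition}[\cite{LL,LX,WW}]\label{local}
For data as in Theorem \ref{main} there are a maximal time $T^*>0$ and a unique strong solution satisfying \eqref{reg} for all $T<T^*$. It conserves mass and obeys the energy identity. If $T^*<\infty$, then $\rho$ is unbounded on $\R^2\times[0,T^*)$.
\end{proposition}

Existence and uniqueness are \cite[Theorem 1.1]{LL}. The last assertion is the usual density criterion (see also \cite{Wang}), and it needs no smallness. Indeed, let $\rho$ be bounded and $T^*<\infty$. The differential inequalities for $\|\nabla\bu\|_2^2+\|P\|_2^2$ and $\|\sqrt\rho\dot\bu\|_2^2+\|P\|_3^3$ in \cite[Section 3.1]{WW} then have an integrable Gronwall coefficient, a multiple of $\|\nabla\bu\|_2^2+\|P\|_2^2$. The higher-order estimates of \cite{LX} then continue the solution.

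By uniqueness the solution is radial. It remains to bound $\rho$. We first prove a monotonicity formula and then derive the bound from it.

\subsection{A monotonicity formula}

We use the test function
\[
\Psi=|\xi|^p+\Psi_1+\Psi_2+\eps\Psi_3 ,
\]
whose three corrections are defined as follows.

\smallskip\noindent\emph{The first correction} is the odd function with $\Psi_1'(0)=0$ and
\[
\Psi_1''=-\delta\sgn(\xi)|\xi|^\eps\zeta(\xi).
\]
It is a symbol of size $C\delta$.

\smallskip\noindent\emph{The second correction} depends on a parameter $W$. Fix a smooth nondecreasing function $\omega_0$ with $\omega_0=0$ on $[0,1]$, $\omega_0(t)=1$ for large $t$, and $t\omega_0'\le\frac1{10}$. Let $F_0$ be smooth and odd with $F_0'(0)=0$ and $0\le F_0'''\le1$, where
\[
F_0'''=1\ \text{ for }K^{-20}\le|x|\le K^{20},\qquad F_0'''=0\ \text{ unless }\tfrac12K^{-20}\le|x|\le2K^{20}.
\]
Let $F$ be $F_0$ times a standard even cutoff, equal to $1$ for $|x|\le X$ and to $0$ for $|x|\ge2X$. Thus $|F^{(j)}|\le CK^{20}|x|^{2-j}$ for $j\le3$. Set
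\[
G(x)=x\exp\Big(-(1+\ell)\int_0^{|x|/X}\omega_0(t)\frac{dt}t\Big)-\kappa F(x).
\]
For $W>0$ define
\begin{gather*}
V=\Big(\frac W{\Lambda r^2}\Big)^{\frac1{p+\ell}},\qquad y=\frac YV,\qquad z=Q(V),\qquad \chi=\frac z{1+z},\\
\Psi_2=\chi V^pG(\xi/V),\qquad \Gamma=\eps\chi^2(1+z)^{1/4}V^p .
\end{gather*}
For $W\le0$ put $\Psi_2=\Gamma=0$. Let $\beta=\ell/(p+\ell)$. At fixed $W$ we have $rV_r=-(1-3\beta)V$ and $rz_r=\beta z$. Hence
\[
r\partial_r\Psi_2=-\chi V^pG_1(\xi/V),\qquad W\partial_W\Psi_2=\chi V^pG_2(\xi/V),
\]
where
\[
G_1=(1-3\beta)(pG-xG')-\beta(1-\chi)G,\qquad G_2=\frac{pG-xG'+(1+\ell)(1-\chi)G}{p+\ell}.
\]
Inside $\eta$, $q$ and $\av\cdot$, these functions are always evaluated at $\xi/V$.

Let $\Theta(x)=\min(x,X^{1+\ell}x^{-\ell})$. Since $\kappa K^{41}X=o(1)$, the term $\kappa F$ is a small perturbation, and direct differentiation gives the following facts.
\begin{itemize}
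\item[(G1)] Each $G_*\in\{G,G_1,G_2\}$ is odd, and $G_*\asymp\Theta$, $|xG_*'|\le C\Theta$ for $x>0$.
\item[(G2)] $xG_2'\le\frac32G_2$ for $x>0$. On $[-X,X]$, $G_1$ is increasing and $G'''=-\kappa F_0'''\le0$.
\item[(G3)] $|G''|+|xG'''|\le C/X$, and $\Psi_2-\chi V^{p-1}\xi$ is a symbol of size $C\delta$.
\item[(G4)] $\big|\partial_x^j\big(G-G_2/G_2'(0)\big)\big|\le C\delta|x|^{p-j}$ for $j=0,1$.
\end{itemize}
For (G3) and (G4) one uses that $G$ is linear for $|x|\le\frac12K^{-20}$, and that $\chi\le\max(1,|x|^{-1-\ell})\zeta(Vx)$. Since $\Theta(ty)\le t^{-\ell}\Theta(y)$ for $t\le1$, we also have
\begin{equation}\label{Th}
\av{\Theta(|\xi|/V)^2}\le C\Theta(y)^2 .
\end{equation}
We shall need
\begin{equation}\label{ee}
\mathfrak e=\frac{\chi\rho\,\Theta(y)}{\Lambda V^\ell}\le\frac{CX}\Lambda\zeta(Y)=\frac{C\delta}K\zeta(Y),\qquad \cX=\mathfrak e\,\frac{PY^{p-1}}r\le\frac{C\delta}K\cS .
\end{equation}
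The first bound holds because $\rho\le CY^\ell$ and $zy^{1+\ell}=Q(Y)$.

\smallskip\noindent\emph{The third correction} treats each velocity level separately. Fix $0\le\phi\in C_c^\infty(\frac12,2)$ with $\phi=1$ on $[\frac23,\frac32]$. For $M\in\R\setminus\{0\}$ let
\[
\phi_M(\xi)=\phi(\xi/M),\qquad \tilde\phi_M=\frac{|M|}\xi\phi_M,\qquad n_M=\frac{\rho\,\eta[\phi_M]}{|M|^\ell}.
\]
Then $n_M\le C$, because $\eta[\phi_M]\le C\min(1,|M|/h)^{1/2}$. Also $n_M=0$ unless $|M|\le2Y$. Let $k(\vartheta)=\min(1,\vartheta^2/\vartheta_0^2)$, where $\vartheta_0$ is a small absolute constant chosen in Lemma \ref{L3}. Put
\begin{gather*}
N_M=\frac1{r^2}\int_0^rk(r'/r)\,n_M(r',t)\,r'dr',\qquad f_M=\Big(N_M+K^{-8}\max(1,Q(M))^{-1/2}\Big)^{1/2},\\
\Psi_3=\int_\R|M|^p\zeta(M)f_M\,\tilde\phi_M(\xi)\frac{dM}{|M|},\qquad \cK=\frac1r\int_\R|M|^{p+1+\ell}\zeta(M)f_Mn_M\frac{dM}{|M|}.
\end{gather*}
Since $f_M\le C$, $\Psi_3$ is a symbol of size $C$. Keeping only $|M|\asymp Y$ in $\cK$ gives
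\begin{equation}\label{T0}
\cT_0:=\min\big(Q(Y),Q(Y)^{-1/2}\big)\cT\le CK^4\cK .
\end{equation}

\smallskip
Now let $c_0>0$ be a small absolute constant, and define the density and the flux
\[
H=\rho\,\eta[\Psi]+\theta\mathfrak g,\qquad J=rq[\Psi]+\theta rg'(\Pi)\dot u+c_0r^2\cB+\Gamma .
\]
Both depend on $W$. We determine $W=W(r,t)$ by
\begin{equation}\label{ode}
W_r=rH,\qquad W(0,t)=0 .
\end{equation}

\begin{proposition}\label{mono}
Let $\gamma\ge\gamma_0$. For a.e.\ $R>0$ and $t\in(0,T^*)$,
\begin{equation}\label{monof}
(\dot W+J)(R,t)+c\int_0^R\Omega\,(\cD+\cB+\eps\cS)\,r\,dr\le0,\qquad \Omega(r)=\exp\int_r^RH_W\,r'dr' .
\end{equation}
\end{proposition}

The proof uses four lemmas.

\begin{lemma}\label{LW}
We have $|H_W|\le C\mathfrak e/r^2\le1/(8r^2)$. Problem \eqref{ode} has a unique solution with $W=O(r)$. It is nonnegative and locally absolutely continuous in $t$, and $\Omega(\dot W+J)\to0$ as $r\to0$ for a.e.\ $t$. Moreover, with $\alpha=C/\Lambda$,
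\begin{equation}\label{coer}
(r^\alpha W)_r\ge c\,r^{1+\alpha}\rho Y^p .
\end{equation}
\end{lemma}
\begin{proof}
The bound on $H_W=\rho\chi V^p\eta[G_2]/W$ follows from (G1), \eqref{Th} and \eqref{ee}. It makes $W\mapsto\int_0^rHr'dr'$ a contraction in each norm $\sup r^{-j}|W|$, $j\in\{\frac12,1,2\}$.

On compact subintervals of $(0,T^*)$, \eqref{reg} shows that $\rho$ and $u$ are locally bounded, that $\Pi\in L^\infty_tH^1$, and that $\rho_t,u_t,\Pi_t\in L^2_{\rm loc}$. Taking $j=1$ gives $W$. Then $\chi V^{p-1}\le W/(\Lambda\kappa r)$ is locally bounded. So the time derivative of $H$ at fixed $W$ is dominated by a function in $L^2_tL^{8/5}_{\rm loc}(\R^2)$. Taking $j=\frac12$ for differences in time gives absolute continuity and $W_t=O(r^{1/2})$ for a.e.\ $t$. For a.e.\ $t$, $\nabla\bu$ and $\dot u$ are bounded near the origin, hence so is $V$ (take $j=2$), and $J=O(r)$. Since $\Omega\le(R/r)^{1/8}$, the limit follows.

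Finally $\av{|\xi|^p}\asymp Y^p$, $\theta g(P)\le C\rho h^p/K$ and $|\eta[\Psi_2]|\le CV^{p-1}Y$. Hence
\[
H\ge c\rho Y^p-C\rho V^p\mathbf 1_{Y\le CV}\ge c\rho Y^p-\frac{C\max(W,0)}{\Lambda r^2}.
\]
This gives $W\ge0$ and \eqref{coer}.
\end{proof}

If $W(r,t)=0$, then $\rho$, $\Pi$ and $u$ vanish on $[0,r]$. So we may assume $W>0$ below.

Let $b>0$ be a small absolute constant. A point $(r,t)$ is \emph{fast} if $|u|\ge(1-b)h$, and \emph{slow} otherwise. At a fast point $Y/3\le|\xi|\le Y$ whenever $su\ge0$. The set $\{u\xi<0\}$ is empty if $h\le|u|$, and by \eqref{Th}
\begin{equation}\label{minor}
\sigma\{u\xi<0\}\le Cb^{1/2},\qquad \av{\Theta(|\xi|/V)\mathbf 1_{u\xi<0}}\le Cb^{1/4}\Theta(y)\qquad\text{at fast points.}
\end{equation}
We write $\cN$, and say \emph{negligible}, for any quantity bounded above by
\[
C\eps\cS+o(1)\big(\cD+\cB+\theta\cA+\cX+\eps\cK+\Gamma/r^2\big).
\]
By Lemma \ref{elem} and $\delta^2/\theta=1/K$, the following are negligible:
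\[
\delta\big(\cD+\sqrt{\cD\cA}+\cM\big),\qquad \eps\big(P|a|Y^\eps+Z^\eps a^2\big).
\]
In $\cP[\Psi_2]$ and $\Gamma_r$ the parameter $W$ is held fixed.

\begin{lemma}\label{L12}
We have $\cP[\Psi_1]\le-c\delta\cS\,\slow+\cN$ and
\[
\cP[\Psi_2]\le-c\chi\Big(\frac{\Theta(y)}{y^p}\cT+\kappa\frac{Ph^2V^{p-3}}r\mathbf 1_{K^{-4}\le y\le K^{16}}\Big)\fast+\cN .
\]
\end{lemma}
\begin{proof}
We apply \eqref{s2}. The function $\partial_r\Psi_1$ is odd and nonincreasing, so $u\,\eta[\partial_r\Psi_1]\le0$. By scaling, $(1+\ell)r\partial_r\Psi_1'=\xi\Psi_1''-(p-1)\Psi_1'$. Thus
\[
\Psi_1'-\xi\Psi_1''+r\partial_r\Psi_1'=-\tfrac\ell{1+\ell}(\Psi_1'+\xi\Psi_1''),
\]
which contributes $O(\eps\delta(\cS+\cM))$. As $\Psi_1''$ is decreasing,
\[
2\av{s\Psi_1''}_\tau=\int s\big[\Psi_1''(u+h(\tau)s)-\Psi_1''(u-h(\tau)s)\big]d\sigma
\]
has a nonpositive integrand. At a slow point take $\tau\ge(1-\frac b2)P$ and $s\ge1-\frac b4$. The two arguments then have opposite signs, and one of them has size at least $cY$. Hence $\cC[\Psi_1]\le-c\delta\cS\,\slow$.

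We turn to the three main terms of \eqref{s2} for $\Psi_2$.

\emph{The first term} is $-\chi V^p\rho a\av{G_1}$. At fast points it is at most $-c\chi\Theta(y)y^{-p}\cT$, by (G1) and \eqref{minor}. At slow points with $y\le X$ it is nonpositive by (G2). At slow points with $y\ge X$ it is at most $C\zeta(Y)\cT\le C\eps\cS$.

\emph{The second term} has the integrand $-\beta\chi V^{p-1}\av{\chi G'+3xG''}_\tau$. By (G3) it equals
\[
-\beta\chi^2V^{p-1}\Pi/r+O(\eps\delta(\cS+\cM))\le\eps\chi^2V^{p-1}|D|/r+\cN .
\]
If $|D|\le(1+z)^{1/4}V/(Kr)$, the first term on the right is at most $\Gamma/(Kr^2)$. Otherwise $|D|\ge V^{2+\ell}/(1+z)$, so that $Z^\eps\ge c\,h(D)^\eps\ge cV^\eps(1+z)^{-1/4}$. The term is then at most $CK\eps\cD$. In both cases it is negligible.

\emph{The third term} is $\cC[\Psi_2]$. For $y\le X$ it is nonpositive by \eqref{ibp} and (G2). At fast points with $K^{-4}\le y\le K^{16}$ it is at most $-c\kappa\chi Ph^2V^{p-3}/r$. For $y\ge X$, \eqref{odd} and (G3) give
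\[
|\cC[\Psi_2]|\le\frac{C\chi}X\Big(\frac hY\Big)^2\frac{PY^{p-1}}r\le\frac{C\Lambda}{X^2}\cX=o(1)\cX,
\]
since $\mathfrak e\asymp\chi(h/Y)^\ell X/\Lambda$ in this range.
\end{proof}

The next lemma collects the terms that come from the dependence on $W$.

\begin{lemma}\label{Lex}
$J_WH-H_WJ+\Gamma_r/r\le-c\cX\,\fast+C\cX\,\slow-\Gamma/r^2+\cN$.
\end{lemma}
\begin{proof}
\emph{Step 1: the entropy terms.} The parts $\rho\eta[\Psi]$ of $H$ and $rq[\Psi]$ of $J$ contribute
\[
\frac{\chi\rho}{\Lambda V^\ell r}\,\Delta(\Pi),\qquad \Delta(\tau)=q^\tau[G_2]\,\eta[\Psi]-\eta[G_2]\,q^\tau[\Psi].
\]
Subtracting a multiple of $G_2$ from $\Psi$ does not change $\Delta$. By (G4) we may therefore replace $\Psi$ by $|\xi|^p+\psi$, where $|\psi|+|\xi\psi'|\le C\delta|\xi|^p$.

By \eqref{ibp}, (G1) and \eqref{Th}, $|q^\tau[G_2]|\le C|\tau|\Theta(Y_\tau/V)/Y_\tau$, where $Y_\tau=|u|+h(\tau)$. Since $\Theta(x)/x$ is nonincreasing and $x^\ell\Theta(x)$ is nondecreasing, this gives
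\begin{equation}\label{qG}
|q^\tau[G_2]|\le C\max(|\tau|,P)\,\Theta(y)/Y .
\end{equation}
So $|\Delta(P)|\le CPY^{p-1}\Theta(y)$, and the contribution of $\psi$ is smaller by a factor $\delta$. By \eqref{ibp}, the contribution of $|\xi|^p$ to $\Delta(P)$ is
\[
\frac{\gamma\ell P}{2h}\iint(s-s')\,|\xi|^p|\xi'|^p\Big(\frac{G_2(\xi/V)}{|\xi|^p}-\frac{G_2(\xi'/V)}{|\xi'|^p}\Big)d\sigma(s)\,d\sigma(s'),
\]
where $\xi'=u+hs'$. By (G2) the integrand is nonpositive if $\xi\xi'>0$. At a fast point it is at most $-c(s-s')^2hY^{p-1}\Theta(y)$ when $su\ge0$ and $s'u\ge0$. Pairs with $\xi\xi'<0$ occur only if $h\ge Y/2$, and by \eqref{minor} they add at most $Cb^{1/4}Y^p\Theta(y)$ to the integral. For $b$ small we conclude that
\[
\Delta(P)\le-cPY^{p-1}\Theta(y)\quad\text{at fast points.}
\]

To pass from $P$ to $\Pi$, we claim that for each $\iota>0$ there is $C_\iota$, independent of $\gamma$, with
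\begin{equation}\label{cont}
|q^\Pi[G_2]-q^P[G_2]|\le(\iota P+C_\iota|D|)\,\Theta(y)/Y .
\end{equation}
If $|D|/P$ is bounded below, this follows from \eqref{qG}. Let $|D|/P$ be small. If $h\le|u|/2$, use the bound on $G_2'$ in (G1). If $h\ge|u|/2$, write the formula \eqref{ibp} for $q^\tau$ as an integral in $t=\xi/Y$. The function $G_2(yt)/\Theta(y)$ is bounded in $L^4(-2,2)$. The density of $s\,d\sigma$ is continuous under dilations in $L^{4/3}(\R)$, uniformly in $\ell$. This proves \eqref{cont}.

It follows that $|\Delta(\Pi)-\Delta(P)|\le C\Theta(y)(\iota PY^{p-1}+C_\iota|D|Z^{p-1})$. Fix $\iota$ small. By \eqref{ee}, the entropy terms are at most $-c\cX\,\fast+C\cX\,\slow+C\delta\cM$.

\emph{Step 2: the terms with $g$ and $\cB$.} By \eqref{qG},
\[
\big|\partial_W(rq[\Psi])\,\theta\mathfrak g\big|\le\frac{C\theta\chi\hat P\,\Theta(y)}{\Lambda V^\ell rY}Z^\eps|D| .
\]
If $\hat P\le2|D|$, this is at most $C\theta\cD/(\Lambda\kappa)$, because $\Theta(y)\le y$ and $\chi\le z$. If $\hat P\le2P\le C\gamma\rho Y^2$, it is at most $C\mathfrak e|D|Z^{p-1}/r\le C\delta\cM$. Next, $\mathfrak e\le\rho rY/(\Lambda\kappa)$, so that
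\[
\big|H_W\,\theta rg'(\Pi)\dot u\big|^2\le C\theta\cA\cdot\frac{\theta\gamma\,\mathfrak e^2|\Pi|\hat h^\eps}{\rho r^2}\le\frac{C}{\Lambda\kappa}\,\theta\cA\,(\cX+\delta\cM).
\]
Also $|H_W|r^2\cB\le C\mathfrak e\cB$. Since $\Lambda\kappa\ge\gamma^{1/4}$, all these terms are negligible.

\emph{Step 3: the terms with $\Gamma$.} We have $r\Gamma_r=(-2+O(\eps))\Gamma\le-\Gamma$ and $|H_W|\Gamma\le C\mathfrak e\Gamma/r^2$. Moreover $0\le\Gamma_W\le C\Gamma/W$, so
\[
\Gamma_WH\le\frac{C\Gamma}W\big(\rho Y^p+\chi\rho V^p\Theta(y)+\theta Z^\eps|D|\big).
\]
The first summand is at most $C\Gamma/(\Lambda r^2)$ if $y\le1$. If $y\ge1$, it equals
\[
\frac{C\eps}{\Lambda\kappa}\,\frac{z(1+z)^{-7/4}}y\,\cT\le\frac{C\eps}{\Lambda\kappa}\cT_0\le o(1)\eps\cK,
\]
by $Q(Y)=zy^{1+\ell}$ and \eqref{T0}. The second summand is $C\mathfrak e\Gamma/r^2$. The third is at most
\[
\eps\chi Z^\eps V|D|/r\le\eps\big(\cM+\cD+\chi^2V^p/r^2\big)
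\]
multiplied by $C\theta/(\Lambda\kappa)$; the displayed bound follows by considering $Z\ge V$ and $Z\le V$. So all three are negligible.
\end{proof}

The gain $\cX$ degenerates at fast points where $y$ is very large and $h/Y$ is very small. The third correction covers these points.

\begin{lemma}\label{L3}
For a suitable absolute constant $\vartheta_0$,
\[
\eps\int_0^R\Omega\,\cP[\Psi_3]\,r\,dr\le\int_0^R\Omega\Big(-c\eps\cK-cK\eps\cS\,\fast\mathbf 1_{y\ge X}+\cN\Big)r\,dr .
\]
\end{lemma}
\begin{proof}
We drop the index $M$ and write $\zeta=\zeta(M)$, $\vartheta=r'/r$. Let $\partial_r^*$ be the derivative in $r$ in which the upper limit of the integral defining $N$ is held fixed. Since $0\le\vartheta k'\le2k$, we have $-4N\le r\partial_r^*N\le-2N$. Hence
\begin{equation}\label{dstar}
|r\partial_r^*(\zeta f)|\le C\zeta f,\qquad r\partial_r^*(\zeta f)\le-\tfrac14\zeta f\quad\text{if }Q(M)>1 .
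\end{equation}
Differentiating $N$ and using \eqref{prod} for $\phi$, we find
\[
(\zeta f)_r=\partial_r^*(\zeta f)+\frac{\zeta\rho\,\eta[\phi]}{2f|M|^\ell r},\qquad
(\zeta f)^{\textstyle\cdot}=u\,\partial_r^*(\zeta f)+\frac{\zeta\,(L-rq[\phi])}{2f|M|^\ell r^2},
\]
where
\[
L=\int_0^r\Big(k(\vartheta)\cP_0[\phi]+\frac{\vartheta k'(\vartheta)}{r'}\big(q[\phi]+\rho u\,\eta[\phi]\big)\Big)r'dr' .
\]
By \eqref{prod} and \eqref{s1},
\[
\cP[\Psi_3]=O\big(\cD+\sqrt{\cD\cA}+\cM+\cS\big)+\int|M|^p(I_1+I_2+I_3)\frac{dM}{|M|},
\]
with
\[
I_1=\rho u\,\eta[\tilde\phi]\,\partial_r^*(\zeta f),\qquad
I_2=\frac{\zeta\rho\,(\eta[\phi]q[\tilde\phi]-q[\phi]\eta[\tilde\phi])}{2f|M|^\ell r},\qquad
I_3=\frac{wL}{r^2},\qquad w=\frac{\zeta\rho\,\eta[\tilde\phi]}{2f|M|^\ell}.
\]

\emph{The term $I_1$.} If $h\le|u|/2$ and $n\ne0$, then $u/M\asymp1$. If also $Q(M)>1$, then \eqref{dstar} gives $I_1\le-c|M|^{1+\ell}\zeta fn/r$. The remaining cases contribute, both to $\int|M|^p|I_1|\frac{dM}{|M|}$ and to $\cK$, at most
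\[
C\zeta(Y)\cT\big(\mathbf 1_{h\ge|u|/2}+\mathbf 1_{Q(Y)\le C}\big)\le C(\cS+\cB),
\]
by \eqref{ST}. So the total is at most $-c_1\cK+C(\cS+\cB)$, with $c_1$ independent of $\vartheta_0$.

\emph{The term $I_2$.} First replace $q$ by $q^P$. Since $|q[\phi]-q^P[\phi]|\le C|D|/|M|$, and likewise for $\tilde\phi$, the total error after multiplication by $\eps$ is at most
\[
C\eps K^4\zeta(Y)\max(1,Q(Y))^{1/4}\frac{\rho Y^{p-1-\ell}|D|}r\le\frac\cD K+\frac{CK^9\eps^2}\kappa\cT_0 .
\]
This is negligible by \eqref{T0}. Next, \eqref{ibp} gives
\[
\eta[\phi]q^P[\tilde\phi]-q^P[\phi]\eta[\tilde\phi]=-\frac{\gamma\ell P}2\iint(s-s')^2\phi(\xi)\phi(\xi')\frac{|M|}{\xi\xi'}\,d\sigma\,d\sigma\le0 .
\]
Consider a fast point with $y\ge X$, and let $M/u\in[0.9,1.1]$. Then $\phi=1$ for $|s|\le\frac1{10}$. So the last expression is at most $-cP/Y$, and $n\ge c\,t^\ell$, where $t=h/Y$. Since $n\le C\rho Y^p/|M|^{p+\ell}$ everywhere, \eqref{coer} gives
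\[
N\le\frac{CW}{|M|^{p+\ell}r^2}\le C\Lambda y^{-2}\le CK^{-8},\qquad\text{so that}\quad f\le CK^{-4}.
\]
Add $|M|^pI_2$, with $q^P$ in place of $q$, to $-c_1/4$ times the integrand of $\cK$. For these $M$ the sum is at most
\[
-c\Big(\frac{t^\ell}f+\frac f{\gamma t^2}\Big)\cS\le-cK\cS .
\]
Indeed, if $t^\ell<Kf$, then $t^\ell\le\frac12$ and $f/(\gamma t^2)\ge2^{1/\ell}/(\gamma K)\ge K$. Integrating in $M$ yields the second gain in the statement.

\emph{The term $I_3$.} Let $r_j=2^jR$ for $j\le0$, and let $v_j=\int_{r_{j-1}}^{r_j}n\,dr/r\le C$. On $(r_{j-1},r_j)$ we have $f^2\ge c\int_{r_{j-1}}^rn\,dr'/r'$. Therefore
\begin{equation}\label{ann}
\int_{r_{j-1}}^{r_j}\frac nf\,\frac{dr}r\le Cv_j^{1/2},\qquad \int_{r_{j-1}}^{r_j}fn\,\frac{dr}r\ge c\,v_j^{3/2}.
\end{equation}
By Fubini's theorem,
\[
\int_0^R\Omega I_3\,r\,dr=\int_0^R\Omega\Big(d_1\cP_0[\phi]+\frac{d_2}{r'}\big(q[\phi]+\rho u\,\eta[\phi]\big)\Big)r'dr',
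\]
where
\[
(d_1,d_2)=\int_{r'}^R\frac{\Omega(r)}{\Omega(r')}\big(k(\vartheta),\vartheta k'(\vartheta)\big)\,w(r)\frac{dr}r .
\]
We have $|w|\le C\zeta n/f$, $\Omega(r)\le\vartheta^{-1/8}\Omega(r')$ and $\zeta|_r\le\vartheta^{-1}\zeta|_{r'}$. So \eqref{ann} gives $|d_1|+|d_2|\le C(\vartheta_0)\zeta|_{r'}$. Thus $\int|M|^pd_i\phi\,\frac{dM}{|M|}$ is a symbol of size $C(\vartheta_0)$, and \eqref{s1} controls the terms with $\cP_0[\phi]$ and $q[\phi]$. In the term with $\rho u\,\eta[\phi]$, the cases $h\ge|u|/2$ and $Q(M)\le1$ at $r'$ contribute at most $C(\vartheta_0)(\cS+\cB)$, as for $I_1$.

In the remaining case $\rho|u|\eta[\phi]\le C|M|^{1+\ell}n$, and only annuli meeting $\{Q(M)>1\}$ are involved. For these annuli put $e_j=\Omega(r_j)r_jv_j^{3/2}$. Since $k'=0$ for $\vartheta>\vartheta_0$, the contribution is at most $C|M|^{1+\ell}$ times
\[
\sum_{r_i\le2\vartheta_0r_j}\Big(\frac{r_i}{\vartheta_0r_j}\Big)^2\Omega(r_j)v_j^{1/2}r_iv_i
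\le C\sum_{r_i\le2\vartheta_0r_j}\Big(\frac{r_i}{r_j}\Big)^{1/4}e_j^{1/3}e_i^{2/3}\le C\vartheta_0^{1/4}\sum_je_j .
\]
Here $C$ does not depend on $\vartheta_0$. By \eqref{ann}, after integration in $M$ this is at most $C\vartheta_0^{1/4}\int_0^R\Omega\cK\,r\,dr$. We fix $\vartheta_0$ so that $C\vartheta_0^{1/4}\le c_1/4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mono}]
By \eqref{ode}, $(\dot W)_r=r(\dot H+DH)$. Separating the derivatives that fall on $W$, we get
\[
(\dot W+J)_r=rH_W(\dot W+J)+r\mathcal R,
\]
where
\[
\mathcal R=\cP[\Psi]+\theta\Big(\dot{\mathfrak g}+D\mathfrak g+\tfrac1r(rg'(\Pi)\dot u)_r\Big)+\frac{c_0}r(r^2\cB)_r+\frac{\Gamma_r}r+J_WH-H_WJ .
\]
By Lemma \ref{LW}, $(\dot W+J)(R)=\int_0^R\Omega\mathcal R\,r\,dr$.

Choose $c_0$ so that $c_0$ times the term $C\cD$ in \eqref{v3} is absorbed by \eqref{v1}. Note that $\theta\gamma=o(1)$, and that $\delta\cS$ absorbs $\cX$ at slow points by \eqref{ee}. Add Lemmas \ref{visclem}, \ref{L12}, \ref{Lex} and \ref{L3}. For large $\gamma$ all terms with a factor $o(1)$ are absorbed, and
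\[
\int_0^R\Omega\mathcal R\,r\,dr\le\int_0^R\Omega\,(-c\,\mathcal G+C\eps\cS)\,r\,dr,
\]
where
\[
\mathcal G=\cD+\cB+\delta\cS\,\slow+\Big(\chi\frac{\Theta(y)}{y^p}\cT+\kappa\chi\frac{Ph^2V^{p-3}}r\mathbf 1_{K^{-4}\le y\le K^{16}}+\cX+K\eps\cS\mathbf 1_{y\ge X}\Big)\fast .
\]
It suffices to show that $\mathcal G\ge cK\eps\cS$ everywhere.

This is clear at slow points, and at fast points with $y\ge X$. Consider a fast point with $y\le X$. If $z\le1$, then $Q(Y)\le CX$, and \eqref{ST} gives $K\eps\cS\le CK\kappa X\cB\le\cB$. If $z\ge1$, then $\chi\ge\frac12$. With $t=h/Y$, the first three terms in the bracket are at least $c\eps\cS$ times
\[
y^{1-p}t^{-2},\qquad \gamma\kappa\,t^2y^{3-p}\,\mathbf 1_{K^{-4}\le y\le K^{16}},\qquad K^{-12}t^\ell y^{1+\ell},
\]
respectively. There are three cases.
\begin{itemize}
\item If $y\le K^{-4}$, the first factor exceeds $K$.
\item If $K^{-4}\le y\le K^{16}$, the product of the first two is at least $c\gamma^{1/4}$, so one of them exceeds $K$.
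\item If $K^{16}\le y\le X$, the third exceeds $K$ when $t\ge1/\gamma$, and the first does when $t\le1/\gamma$.
\end{itemize}
Every largeness condition on $\gamma$ used above involves only absolute constants. This fixes $\gamma_0$ and proves \eqref{monof}.
\end{proof}

\subsection{Upper bound of density}\label{sec:dens}

We enlarge $\gamma_0$, if necessary, so that $\alpha=C/\Lambda\le\beta/2$. From now on $\gamma\ge\gamma_0$ is fixed, and constants may depend on $\gamma$, the solution and $T^*$.

\begin{proposition}\label{dens}
If $T^*<\infty$, then $\rho$ is bounded on $\R^2\times[0,T^*)$.
\end{proposition}
\begin{proof}
We work on $[t_0,T^*)$ with $t_0=T^*/2$. By the energy identity, $d(t)=1+\|\nabla\bu\|_2$ belongs to $L^2(0,T^*)$. Also $u^2=2\int_0^ruu_r\,dr'\le Cd^2$.

\emph{Step 1: away from the center.} Let $\Phi=\int_r^\infty\rho u\,dr'$. Since $\Pi=\int_r^\infty\rho\dot u\,dr'$, we have the classical identity (compare \cite{KS,VK})
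\begin{equation}\label{kaz}
(\log\rho-\Phi)^{\textstyle\cdot}+P=\int_r^\infty\rho a^2\,r'dr'
\end{equation}
along particle paths on which $\rho>0$. The mass $m(r,t)=\int_0^r\rho\,r'dr'$ is constant along paths. Let $m_*=m(\infty,t)$. The bound on $\int P\,dx$ gives $r\ge r_1>0$ where $m\ge m_*/4$. The first moment of $\rho$ grows at most linearly, so $r\le r_2$ where $m\le3m_*/4$. For $r\ge r_1$, both $\Phi$ and the right side of \eqref{kaz} are bounded by the mass and the energy. Hence $\rho\le C$ on
\[
I(t)=\{r:\ m_*/4\le m\le3m_*/4\}\subset[r_1,r_2].
\]

\emph{Step 2: $W$ is bounded.} Take $0\le\varphi\in C_c^\infty(m_*/4,3m_*/4)$ with integral one, and set
\[
\mathcal F(t)=\int W\varphi(m)\rho\,r\,dr .
\]
We have $\|\Pi\|_{L^2(I)}\le Cd$, hence $\int_I(\rho Y^p+g(\Pi))\,dr\le Cd^{5/4}$. On $I$, $|W_r|\le C(W+\rho Y^p+g(\Pi))$. Therefore $\sup_IW\le C(\mathcal F+d^{5/4})$.

We estimate the average of $-J$. The last two terms of $J$ are nonnegative. Since $\rho\dot u\,g'(\Pi)=-g(\Pi)_r$, an integration by parts gives
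\[
\Big|\int rg'(\Pi)\dot u\,\varphi(m)\rho\,r\,dr\Big|=\Big|\int g(\Pi)\big(r^2\varphi(m)\big)_r\,dr\Big|\le Cd^2 .
\]
On $I$ we also have
\[
|q[\Psi]|\le C|\Pi|(Z^{p-1}+V^{p-1})\le C|\Pi|\big(1+|\Pi|+|u|^{1+\eps}+W^{3/5}\big).
\]
Averaging \eqref{monof} in $R$ against $\varphi(m)\rho R\,dR$ now yields
\[
\mathcal F'+c\int\Big(\int_0^R\Omega(\cD+\cB+\cS)\,r\,dr\Big)\varphi(m)\rho R\,dR\le Cd^2(1+\mathcal F).
\]
By Gronwall's inequality, $\mathcal F$ is bounded and the second term is integrable on $[t_0,T^*)$. By \eqref{coer},
\begin{equation}\label{sub}
W\le Cr^{-\alpha}\ \text{ for }r\le r_1,\qquad \int_0^{r_1}\rho Y^pr^{1+\alpha}\,dr\le C .
\end{equation}

\emph{Step 3: the center.} By \eqref{sub},
\[
z=Cr^\beta W^{\frac{1+\ell}{p+\ell}}\le Cr^{\beta/2}\qquad\text{for }r\le r_1 .
\]
Since $r|H_W|\le C\chi/r$ and $\chi\le\min(1,z)$, it follows that $\Omega\ge c$ for $0<r\le R\le r_2$. So $\cD+\cB+\cS$ is integrable over $\{|x|\le r_1\}\times[t_0,T^*)$. By \eqref{e1} the same holds for $Z^\eps a^2$. As $\rho\le1+\rho^2\le1+CZ^\eps$, we obtain
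\begin{equation}\label{crit}
\int_{t_0}^{T^*}\!\!\int_0^\infty\rho a^2\,r\,dr\,dt<\infty .
\end{equation}
Next let $n=(p+\ell)/(1+\ell)$. Then $n>2+\alpha$ and $(\rho|u|)^n\le C\rho Y^p$. By H\"older's inequality and \eqref{sub},
\[
\int_0^{r_1}\rho|u|\,dr\le C\Big(\int_0^{r_1}r^{-\frac{1+\alpha}{n-1}}dr\Big)^{1-\frac1n}\le C .
\]
Thus $\Phi$ is bounded. Integrating \eqref{kaz} along particle paths and using \eqref{crit}, we conclude that $\rho\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\gamma\ge\gamma_0$, and let $(\rho,\bu)$ be the maximal solution of Proposition \ref{local}. If $T^*$ were finite, the density would be bounded by Proposition \ref{dens} and unbounded by Proposition \ref{local}. Hence $T^*=\infty$, and \eqref{reg} holds for every $T$. \qed

\end{document}
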